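\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ba}{\boldsymbol{a}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\bd}{\boldsymbol{d}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\bh}{\boldsymbol{h}}
\newcommand{\bo}{\boldsymbol{o}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\bq}{\boldsymbol{q}}
\newcommand{\bw}{\boldsymbol{w}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

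\title{An Almost-Linear Time Algorithm for Sums of\\ Convex Submodular Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that minimizes a sum of $m$ convex submodular functions, each depending on at most $k$ real variables, to accuracy $\eps$ in time $m^{1+o(1)}(k\log(1/\eps))^{O(1)}$. It needs only values and subgradients of the terms. For $k\ge3$, the previous high-accuracy methods we know of are general-purpose and take more than quadratic time on sparse instances.

The algorithm rests on a nonlinear form of an idea of Pirazzini and Spielman: eliminating variables and rescaling by the current point can expose a graph. We show that each term is controlled by its two-variable marginals, and that a power-cone smoothing turns the resulting models into ordinary minimum-cost flow problems.

We also obtain a dichotomy. For every finite family of piecewise-linear convex terms, minimizing sums is either possible in almost-linear time or as hard as general linear programming. As a consequence, every finite-valued constraint satisfaction problem on three labels is either NP-hard or exactly solvable in almost-linear time.
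\end{abstract}

\section{Introduction}

A function $f:[0,1]^k\to\R$ is \emph{submodular} if
\[
f(\by\wedge\by')+f(\by\vee\by')\le f(\by)+f(\by')\qquad\text{for all }\by,\by',
\]
where $\wedge$ and $\vee$ are the entrywise minimum and maximum. We study the problem
\begin{equation}\label{eq:main}
\min_{\by\in[0,1]^n}F(\by),\qquad F(\by)=\sum_{e=1}^m f_e(\by_{S_e}),\qquad |S_e|\le k,
\end{equation}
in which every term is convex and submodular. When each term is a convex function of a difference $y_v-y_u$, this is the dual of a minimum-cost flow problem.

Terms with more variables describe interactions that edges cannot. Examples include Lov\'asz extensions of submodular set functions, weighted maxima, log-sum-exp functions, and negated geometric means. Sums of such terms arise as higher-order energies in inference \cite{Bac19} and as the potentials whose minimizers are equilibrium prices for substitute goods \cite{MSY16}.

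Flow problems can now be solved in almost-linear time \cite{CKL22,BCK23}, and it is natural to ask whether the same holds for \eqref{eq:main}. The answer is known to be yes for Lov\'asz extensions, by a reduction of Axiotis, Karczmarz, Mukherjee, Sankowski and Vladu \cite{AKM21}. It has remained open beyond that case. Already for $k=3$, we know of nothing faster than cutting planes \cite{JLSW20} or, when barriers for the terms are supplied, a general interior point method \cite{LSZ19}. Some hypothesis on the terms is needed, because arbitrary convex functions of three variables encode all of linear programming.

Our main theorem answers the question.

\begin{theorem}\label{thm:main}
Suppose every $f_e$ is convex and submodular, and is given by an oracle that returns its value and a subgradient of $\ell_1$-norm at most $1$. For $0<\eps<1/2$, Algorithm~\ref{alg:main} deterministically computes $\by\in[0,1]^n$ with $F(\by)\le\min F+\eps$ in time $m^{1+o(1)}(k\log\frac1\eps)^{O(1)}$.
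\end{theorem}

Other boxes and Lipschitz constants reduce to this case by scaling. Time is counted in operations on real numbers, as specified in Section~\ref{sec:prelim}. Table~\ref{tab:comparison} places the bound next to earlier ones.

\begin{table}[ht]
\centering
\caption{High-accuracy algorithms for \eqref{eq:main} with $k$ fixed. Polylogarithmic factors are omitted. The bounds for \cite{AKM21} use the flow algorithm of \cite{CKL22}.}
\label{tab:comparison}
\begin{tabular}{llcc}
\toprule
Algorithm & Terms & Runtime & $n=\Theta(m)$\\
\midrule
\cite{JLSW20} & convex & $nm+n^3$ & $m^3$\\
\cite{LSZ19} & convex, barriers given & $m^{2.38}$ & $m^{2.38}$\\
\cite{TS26} & convex, barriers given, $k=2$ & $m+n\sqrt m$ & $m^{3/2}$\\
\cite{KS09} with \cite{AKM21} & L$^\natural$-convex on integers & $nm^{1+o(1)}$ & $m^{2+o(1)}$\\
\cite{AKM21} & submodular set functions & $m^{1+o(1)}$ & $m^{1+o(1)}$\\
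This work & convex submodular & $m^{1+o(1)}$ & $m^{1+o(1)}$\\
\bottomrule
\end{tabular}
\end{table}

The algorithm uses only one consequence of submodularity, and for piecewise-linear terms we can say exactly how far it extends. A \emph{crease} of a piecewise-linear convex function is a facet shared by two of its pieces. The crease \emph{involves} the variables on which the difference of the two affine pieces depends.

Let $\Gamma$ be a finite set of piecewise-linear convex functions on unit cubes. The problem $\mathrm{Min}(\Gamma)$ is to minimize a sum of $m$ terms over $[0,1]^n$. Each term is either $c\,y_i$ with $|c|\le W$, or $c\,f(T_1(y_{i_1}),\dots,T_k(y_{i_k}))$ with $0\le c\le W$, $f\in\Gamma$, and affine maps $T_j:[0,1]\to[0,1]$. Here $W\ge2$.

\begin{theorem}\label{thm:dichotomy}
Fix $\Gamma$.
\begin{enumerate}
\item If every crease of every $f\in\Gamma$ involves at most two variables, then $\mathrm{Min}(\Gamma)$ can be solved to accuracy $\eps$ in time $m^{1+o(1)}\log^{O(1)}(W/\eps)$.
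\item Otherwise, for any $\bb,\bc$ and any matrix $\bA$ with $s$ nonzero entries and no zero row or column, the problem $\min_{\by\in[0,1]^n}\ip{\bc}{\by}+\|\bA\by-\bb\|_1$ can be rewritten in $O(s)$ time as an instance of $\mathrm{Min}(\Gamma)$ with $O(s)$ terms. Its parameter $W$ is polynomial in $s$ and the largest magnitude in the input.
\end{enumerate}
\end{theorem}

The problem in the second part is the penalized form of a general linear program with bounded variables. The two theorems also give exact algorithms for discrete problems, whose definitions we recall in Section~\ref{sec:applications}.

\begin{corollary}\label{cor:discrete}
\leavevmode
\begin{enumerate}
\item A sum of $m$ L$^\natural$-convex functions on $\{0,\dots,D\}^n$, each depending on at most $k$ variables and taking integer values in $[-W,W]$, can be minimized exactly in time $m^{1+o(1)}(k\log(DW))^{O(1)}$.
\item For every finite set of rational-valued cost functions on at most three labels, the valued constraint satisfaction problem is either NP-hard or exactly solvable in time $m^{1+o(1)}\log^{O(1)}W$. Here $m$ is the number of terms and $W$ bounds their integer weights.
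\end{enumerate}
\end{corollary}

We have not optimized the polynomials in $k$ and in the logarithms, and we make no claim of practicality. We do not analyze finite-precision arithmetic, and we do not know whether the last statement holds for four or more labels.

\subsection{Techniques and proof overview}

Our starting point is the algorithm of Pirazzini and Spielman \cite{PS26} for the $p\to q$ norm of a non-negative matrix. Their problem has no visible graph. They write it with power cones, eliminate auxiliary variables by a Schur complement, and scale each remaining variable by its current value. Every local Hessian then becomes the Laplacian of an edge plus a positive diagonal. We carry out both the elimination and the scaling on functions, where they do so on Hessians. This lets us take long steps with a flow solver and avoid the $\sqrt m$ iterations of an interior point method.

The analogue of a Schur complement is a \emph{marginal}, obtained by minimizing over all variables but two. After any affine lower bound is subtracted from a submodular term, what remains is within a factor $k^2$ of its largest marginal (Lemma~\ref{lem:lattice}). Marginals are convex functions in the plane, and few tangent planes describe them adequately (Lemma~\ref{lem:cuts}).

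These tangent planes lose a factor in value and also distort distances. Because of this, neither the objective nor a lower bound for it is guaranteed to improve. We show that one of the two always does (Lemma~\ref{lem:progress}). The result is a short sequence of linear programs with two variables per constraint.

Those programs have arbitrary coefficients, so they are not yet flow problems. We replace each constraint by a power-cone term and rescale by the current point. Throughout a multiplicative box, the term then behaves like a function of a difference plus a diagonal quadratic (Theorem~\ref{thm:local}). Submodularity shows that logarithmically many boxes suffice (Lemma~\ref{lem:power}).

\subsection{Related work}

The closest earlier work is \cite{AKM21}, which approximates residual set functions by directed cut functions and refines a dual solution by flow computations. Our dual step is the continuous version of theirs. The primal step and the rescaling are needed because real-valued terms can be curved and need not be invariant under translation. An exact reduction to edges should not be expected, since some submodular set functions of four variables cannot be expressed by binary ones \cite{ZCJ09}. Dong, Jiang, Lee, Padmanabhan and Ye \cite{DJL22} minimize general convex sums with nearly-linearly many oracle calls, but their total running time is a larger polynomial. Yoshida \cite{Yos26} solves hypergraph Laplacian systems in almost-linear time. That result concerns one specific type of term and allows unbounded arity.

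The two-variable case is a subroutine for us. Daitch and Spielman \cite{DS08} treated it for generalized flows by rescaling M-matrices. Later bounds are $\widetilde O(m+n^{3/2})$ for linear programs \cite{JKLS25} and $\widetilde O(m+n\sqrt m)$ for convex terms \cite{TS26}. These are too slow for our purpose, so Section~\ref{sec:flow} proves what we need.

Several ingredients are borrowed. Lemma~\ref{lem:lattice} is a quantitative form of the fact that a sublattice of a product is determined by its two-dimensional projections \cite{BP75,Top76}. We use iterative refinement in the manner of \cite{AKPS19}, steps confined to boxes as in \cite{CMTV17}, a doubling of variables as in \cite{HMNT93}, and tangent approximation by bisection as in \cite{Rot92}. The condition on creases is dual to that defining polybasic polyhedra \cite{FMTK04}. The hardness in Theorem~\ref{thm:dichotomy} uses the familiar splitting of a long equation into short ones \cite{Ita78,DKZ22}.

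\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and model of computation}

Vectors are bold, $\circ$ is the entrywise product, and $t_+=\max(t,0)$. We write $[\ba,\bb]$ for a box and $Q$ for $[0,1]^n$. A \emph{$\delta$-minimizer} is a feasible point whose value is within $\delta$ of the minimum. Lipschitz constants refer to the $\ell_\infty$-norm. An oracle \emph{with bound $L$} returns, at any point of the cube, the value and a subgradient of $\ell_1$-norm at most $L$.

We assume that every variable occurs in a term, so $n\le km$. By padding, we also assume that every term has at least two variables. Oracle calls, comparisons, arithmetic and real powers have unit cost. Rounding is used only to produce integers with polylogarithmically many bits.

We will repeatedly use the following bound for non-negative sequences and $K\ge1$:
\begin{equation}\label{eq:recurrence}
g_{t+1}\le(1-1/K)g_t+\delta\ \text{ for all }t\quad\Longrightarrow\quad g_t\le e^{-t/K}g_0+K\delta .
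\end{equation}

\subsection{Convex optimization}

\subsubsection{Accuracy certificates}

The ellipsoid method can be made to certify its own accuracy. We apply it only in dimension less than $k$.

\begin{theorem}[\cite{NOR10}]\label{thm:certificate}
Let $g$ be convex on $[0,1]^d$, with an oracle of bound $L\ge1$, and let $0<\delta<1/2$. In deterministic time $(d\log(L/\delta))^{O(1)}$ one can compute query points $\bq_i$, with returned subgradients $\bg_i$, and convex weights $\lambda_i$ such that $\sum_i\lambda_i\ip{\bg_i}{\bq_i-\bq}\le\delta$ for all $\bq\in[0,1]^d$.
\end{theorem}

\subsubsection{Minimum-cost flow}

\begin{theorem}[\cite{BCK23}]\label{thm:flow}
There is a deterministic algorithm that computes an exact minimum-cost flow in time $M^{1+o(1)}\log U\log C$, on a graph with $M$ edges whose demands and capacities are integers bounded by $U$ and whose costs are integers bounded by $C$.
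\end{theorem}

We use this through its dual. Appendix~\ref{app:flow} gives the routine derivation.

\begin{lemma}\label{lem:tension}
Let $Z\subseteq[-1,1]^n$ be a box containing $0$, and put $z_0=0$. Let $c_j\ge0$ and $u_j,v_j\in\{0,\dots,n\}$, and let $W\ge2$ bound all $|g_i|$, $c_j$ and $|s_j|$. For $0<\delta<1$, a $\delta$-minimizer over $Z$ of
\[
\ip{\bg}{\bz}+\sum_{j=1}^Mc_j(z_{v_j}-z_{u_j}-s_j)_+
\]
can be computed in time $(M+n)^{1+o(1)}\log^2(W/\delta)$.
\end{lemma}

\subsubsection{Hinge approximations}

\begin{lemma}\label{lem:hinge}
Let $r:\R\to\R$ be convex and differentiable, with $r(0)=r'(0)=0$ and $|r'|\le L$ on $[-D,D]$. From $O(\log(2+LD/\delta))$ values of $r'$ we can construct a sum $\tilde r$ of at most that many functions $c_i(\pm t-s_i)_+$, with $c_i>0$, $0<s_i\le D$ and $\sum_ic_i\le2L$, such that
\[
r(t)\le\tilde r(t)+\delta\qquad\text{and}\qquad\tilde r(t/2)\le r(t)/2\qquad\text{for }|t|\le D.
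\]
\end{lemma}
\begin{proof}
The two half-lines are symmetric, so consider $t\ge0$. Put $s_i=2^{-i}D$, and choose $J\ge1$ with $Ls_J\le\delta$. Let $\tilde r$ vanish on $[0,s_J]$ and have slope $r'(s_{i-1})$ on $(s_i,s_{i-1})$ for $1\le i\le J$. This is a sum of hinges of total weight $r'(D)\le L$. We have $\tilde r'(t)\ge r'(t)$ on $(s_J,D)$ and $\tilde r'(t)\le r'(2t)$ on $(0,D)$, except at breakpoints. Integrating, and using $r(s_J)\le\delta$, gives the two claims.
\end{proof}

\section{A two-variable formulation of submodular terms}\label{sec:marginals}

For a convex function $\rho$ on $[0,1]^k$ and $u\ne v$, define the \emph{marginal}
\[
\rho_{uv}(\by)=\min\{\rho(\by'):\by'\in[0,1]^k,\ y'_u=y_u,\ y'_v=y_v\}.
\]
It is convex, depends only on $(y_u,y_v)$, and is $L$-Lipschitz if $\rho$ is. It is also the largest function of these two variables that lies below $\rho$.

\begin{definition}\label{def:determined}
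Let $\kappa\ge1$. A convex function $f$ on $[0,1]^k$ is \emph{$\kappa$-determined} if, for every affine function $\ell\le f$ on the cube, the residual $\rho=f-\ell$ satisfies
\begin{equation}\label{eq:determined}
\rho(\by)\le\kappa\max_{u\ne v}\rho_{uv}(\by)\qquad\text{for all }\by\in[0,1]^k.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:lattice}
Every convex submodular function on $[0,1]^k$ is $k^2$-determined.
\end{lemma}
\begin{proof}
The residual $\rho$ is submodular and non-negative. Hence both $\rho(\bp\wedge\bq)$ and $\rho(\bp\vee\bq)$ are at most $\rho(\bp)+\rho(\bq)$. Fix $\by$, and let $\by^{uv}$ attain the minimum that defines $\rho_{uv}(\by)$. The point $\bigwedge_{v\ne u}\by^{uv}$ is at most $\by$ and agrees with $\by$ in coordinate $u$. Therefore
\[
\by=\bigvee_u\bigwedge_{v\ne u}\by^{uv},\qquad\text{and so}\qquad\rho(\by)\le\sum_u\sum_{v\ne u}\rho_{uv}(\by).\qedhere
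\]
\end{proof}

A \emph{cut} for $\rho$ is an affine function that depends on at most two variables and lies below $\rho$ on the cube. The next lemma finds a few cuts with the following property: moving most of the way to a point where they are all small halves $\rho$.

\begin{lemma}\label{lem:cuts}
Let $\rho:[0,1]^k\to[0,2L]$ be convex, have an oracle of bound $L\ge1$, and satisfy \eqref{eq:determined}. Let $\eta=1/(6\kappa)$, $0<\delta<1/2$ and $\by\in[0,1]^k$. In time $(k\kappa\log(L/\delta))^{O(1)}$ we can compute at most $N=O(k^2\kappa^2\log^3(\kappa L/\delta))$ cuts $a_j$, each $L$-Lipschitz, such that for all $\by'\in[0,1]^k$,
\begin{equation}\label{eq:cuts}
\rho\big(\eta\by+(1-\eta)\by'\big)\le\tfrac12\rho(\by)+2\kappa\max_ja_j(\by')_++12\kappa\delta .
\end{equation}
\end{lemma}
\begin{proof}
Fix $u\ne v$ and regard $\varphi=\rho_{uv}$ as a function on the unit square. We construct cuts at a point, then along a line, and then in the whole square.

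\emph{At a point.} Given $\bp\in[0,1]^2$, apply Theorem~\ref{thm:certificate} to $\rho(\bp,\cdot)$. Use its weights to average the tangent planes of $\rho$ at the points $(\bp,\bq_i)$. (If $k=2$, take the tangent plane at $\bp$.) The average lies below $\rho$ on the cube, and it is at least $\varphi(\bp)-\delta$ when the coordinates $u,v$ are fixed to $\bp$. Minimizing it over the other coordinates gives an $L$-Lipschitz affine function $a_{\bp}$ with
\[
a_{\bp}\le\varphi,\qquad a_{\bp}(\bp)\ge\varphi(\bp)-\delta .
\]

\emph{Along a line.} Consider a segment $\{s\}\times[0,1]$, and bisect it recursively. An interval with endpoints $\bp_0,\bp_1$ and midpoint $\bp$ is accepted if
\[
a_{\bp}(\bp_i)\ge(1-\eta)a_{\bp_i}(\bp_i)-3\delta\qquad\text{for }i=0,1,
\]
and is split otherwise. On an accepted interval we have $a_{\bp}\ge(1-\eta)\varphi-4\delta$. Indeed, this holds at the endpoints, and $(1-\eta)\varphi-a_{\bp}$ is convex.

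Suppose $\varphi+\delta$ stays between $\nu$ and $(1+\eta/2)\nu$ on an interval, for some $\nu>0$. Then
\[
a_{\bp}(\bp_1)=2a_{\bp}(\bp)-a_{\bp}(\bp_0)\ge2\varphi(\bp)-2\delta-\varphi(\bp_0)\ge(1-\eta/2)\nu-3\delta\ge(1-\eta)\varphi(\bp_1)-3\delta .
\]
The same holds at $\bp_0$, so the interval is accepted. In particular, every interval of length at most $\eta\delta/(2L)$ is accepted. Since $\varphi$ is convex, $\log(\varphi+\delta)$ has total variation at most $2\log(1+2L/\delta)$ on the segment. Hence $O(\kappa\log(L/\delta))$ intervals are split at each depth, and the segment needs $O(\kappa\log^2(\kappa L/\delta))$ cuts.

\emph{In the square.} Choose $I=O(\kappa\log(L/\delta))$ with $(1-\eta)^I\le\delta/L$. Treat the segments with $s=y_u$ and with $s=y_u\pm(1-\eta)^i$ for $0\le i\le I$, whenever $s\in[0,1]$. Let $A$ be the maximum of $0$ and all the cuts found. Then $A$ is convex and $L$-Lipschitz, and $0\le A\le\varphi\le\rho$.

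Write $\bh=\by'-\by$. There is $\lambda\in[1-\eta,1]$ such that $\by+\lambda\bh$ is within $\delta/L$ of one of the segments. If $|h_u|\ge(1-\eta)^I$, choose $\lambda$ to land on a segment, and otherwise take $\lambda=1$. It follows that
\[
(1-\eta)\varphi(\by+\lambda\bh)\le A(\by+\lambda\bh)+6\delta\le\eta\rho(\by)+A(\by')+6\delta .
\]
The point $\by+(1-\eta)\bh$ is a convex combination of $\by$ and $\by+\lambda\bh$, with weight at most $\eta$ on $\by$. As $1-\eta\ge1/2$,
\[
\varphi\big(\by+(1-\eta)\bh\big)\le\eta\rho(\by)+\varphi(\by+\lambda\bh)\le3\eta\rho(\by)+2A(\by')+12\delta .
\]
Collect the cuts for all pairs $u,v$ and apply \eqref{eq:determined}.
\end{proof}

\section{A primal-dual method for $\min F$}\label{sec:outer}

Throughout this section the terms are $\kappa$-determined and have oracles of bound $1$. We regard each $f_e$ as a function on $Q$. Algorithm~\ref{alg:main} maintains a point $\by$ and affine functions $\ell_e\le f_e$ of the variables in $S_e$. Define
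\[
\mathrm{LB}=\min_Q\sum_e\ell_e,\qquad\rho_e=f_e-\ell_e,\qquad\rho_0=\sum_e\ell_e-\mathrm{LB},\qquad G=F(\by)-\mathrm{LB}.
\]
All residuals are non-negative on $Q$, and $F-\mathrm{LB}=\rho_0+\sum_e\rho_e$. Given at most $N$ cuts $a_{ej}$ for each $\rho_e$, the \emph{model} is
\[
H=\rho_0+\frac1N\sum_{e,j}(a_{ej})_+ .
\]
The subroutine \textsc{ModelSolve}, supplied by Lemma~\ref{lem:model}, takes an accuracy $\gamma$ and returns $\by'\in Q$ and multipliers $\theta_{ej}\in[0,1]$ with
\begin{equation}\label{eq:model}
\min_Q\Big(\rho_0+\frac1N\sum_{e,j}\theta_{ej}a_{ej}\Big)\ge H(\by')-\gamma .
\end{equation}

\begin{algorithm}[ht]
\caption{\textsc{SumMinimize}}\label{alg:main}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{Oracles for $\kappa$-determined terms $f_1,\dots,f_m$, accuracy $0<\eps<1/2$.}
\Output{An $\eps$-minimizer of $F$ over $Q$.}
Set $\eta=\frac1{6\kappa}$, $\delta=\frac{\eps}{96\kappa m}$, $T=\lceil\log_{4/3}\frac m\eps\rceil$ and $L=2+m\eta^{-T}$\;
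Take $N$ from Lemma~\ref{lem:cuts} and set $\gamma=\frac{\eps}{32\kappa N}$\;
Set $\by=\frac12\one$, and let $\ell_e$ be the tangent plane of $f_e$ returned at $\by$\;
\While{$G>\eps$}{
For each $e$, compute cuts $a_{ej}$ for $\rho_e$ at $\by$ (Lemma~\ref{lem:cuts})\;
$(\by',\theta)=\textsc{ModelSolve}(H,\gamma)$\;
\eIf{$H(\by')\le G/(16\kappa N)$}{
$\by\leftarrow\eta\by+(1-\eta)\by'$\tcp*{primal step}
}{
$\ell_e\leftarrow\ell_e+\frac1N\sum_j\theta_{ej}a_{ej}$ for every $e$\tcp*{dual step}
}
}
\Return $\by$
\end{algorithm}

\subsection{Initialization}

At the start $\sum_e\ell_e(\by)=F(\by)$, and every point of $Q$ is within $1/2$ of $\by$. Hence $G\le m/2$. The slopes of the $\ell_e$ change during the algorithm, and the next lemma keeps them under control.

\begin{lemma}\label{lem:slopes}
Suppose that $\ell_e\le f_e$ for all $e$, that $G\le m/2$, and that at most $T$ primal steps have been taken. Then each $\rho_e$ satisfies the hypotheses of Lemma~\ref{lem:cuts}, and $\rho_0$ is $mL$-Lipschitz.
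\end{lemma}
\begin{proof}
A primal step shrinks the distance from $\by$ to the boundary of $Q$ by a factor of at most $1/\eta$. So this distance is at least $d=\eta^T/2$. For $\|\bh\|_\infty\le d$,
\[
\ip{\nabla\ell_e}{\bh}=\ell_e(\by+\bh)-\ell_e(\by)\le f_e(\by+\bh)-f_e(\by)+\rho_e(\by)\le d+G .
\]
Thus $\|\nabla\ell_e\|_1\le1+G/d\le L-1$. This gives the oracle bound for $\rho_e$ and the claim about $\rho_0$. Finally, $\rho_e\le\rho_e(\by)+L\le2L$ on $Q$.
\end{proof}

\subsection{Termination}

\begin{lemma}\label{lem:progress}
A primal step multiplies $G$ by at most $3/4$, and a dual step multiplies it by at most $1-1/(32\kappa N)$. Algorithm~\ref{alg:main} returns an $\eps$-minimizer after $O(\kappa N\log(m/\eps))$ iterations.
\end{lemma}
\begin{proof}
We argue by induction on the iterations. If the stated decreases have occurred so far and $G>\eps$, then fewer than $T$ primal steps have been taken. So Lemma~\ref{lem:slopes} applies.

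Consider a primal step to $\by^+=\eta\by+(1-\eta)\by'$. Since $\rho_0$ is affine and non-negative, $\rho_0(\by^+)\le\frac12\rho_0(\by)+\rho_0(\by')$. Adding \eqref{eq:cuts} for all $e$ gives
\[
F(\by^+)-\mathrm{LB}\le\frac G2+2\kappa N\,H(\by')+12\kappa m\delta\le\frac G2+\frac G8+\frac\eps8\le\frac34G .
\]

Now consider a dual step. Each $\theta_{ej}a_{ej}$ is at most $\rho_e$, because $a_{ej}\le\rho_e$ and $\rho_e\ge0$. There are at most $N$ of them, so the new $\ell_e$ still lies below $f_e$. The increase in $\mathrm{LB}$ is the left side of \eqref{eq:model}, which is at least
\[
\frac G{16\kappa N}-\frac\eps{32\kappa N}\ge\frac G{32\kappa N}.
\]

The iteration bound follows from $G\le m/2$ at the start. Since $\mathrm{LB}\le\min F$, the output is an $\eps$-minimizer.
\end{proof}

It remains to implement \textsc{ModelSolve} in almost-linear time.

\section{Fast model step using flow solvers}\label{sec:flow}

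Fix $0<\tau\le1/2$. A \emph{power term} is a function on $[0,1]^n$ of the form
\begin{equation}\label{eq:power}
\psi(\bw)=\max_{0\le x\le1}\big\{x\,\xi(\bw)-s\,w_u^\tau\,x^{1+\tau}\big\},\qquad\xi(\bw)=\alpha w_v-\beta w_u,
\end{equation}
where $u\ne v$, $\alpha,\beta\ge0$ and $s>0$. For $w_u>0$ the maximizer is
\begin{equation}\label{eq:maximizer}
x=\min\Big\{1,\Big(\frac{\xi(\bw)_+}{(1+\tau)\,s\,w_u^\tau}\Big)^{1/\tau}\Big\}.
\end{equation}
Where $x<1$, the term is a multiple of $\xi_+^{1+1/\tau}/w_u$, whose epigraph is described by a power cone of the kind used in \cite{PS26}. For small $\tau$ it is a substitute for the hinge $(\xi-s)_+$.

\begin{lemma}\label{lem:basic}
A power term is convex and submodular, and $(\xi-s)_+\le\psi\le\alpha$. If $w_u\ge2^{-1/\tau}$, then
\[
\psi(\bw)\le(\xi(\bw)-s/4)_++2^{-1/\tau}\alpha .
\]
\end{lemma}
\begin{proof}
The function $\psi$ is a maximum of convex functions of $\bw$. For $w_u>0$ we have $\partial\psi/\partial w_v=\alpha x$, which is non-increasing in $w_u$ by \eqref{eq:maximizer}. This gives submodularity, which extends to $w_u=0$ by continuity. Taking $x\in\{0,1\}$ gives the lower bound, and $x\xi\le\alpha$ gives the upper bound.

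Suppose $w_u\ge2^{-1/\tau}$. If $x\ge2^{-1/\tau}$, then $w_u^\tau x^\tau\ge1/4$, and the expression in \eqref{eq:power} is at most $x(\xi-s/4)$. For smaller $x$ it is at most $2^{-1/\tau}\alpha$.
\end{proof}

The factor $w_u^\tau$ barely changes the value of the term, but it supplies curvature in $w_u$. After rescaling by the current point, this curvature absorbs everything that is not a function of a difference. The following is our counterpart of the decomposition into a Laplacian and a diagonal in \cite{PS26}.

\begin{theorem}\label{thm:local}
Let $\psi$ be a power term, let $\bw\in(0,1]^n$, and put $K=2^{14}/\tau^2$. In constant time we can compute
\begin{itemize}
\item a linear form $\lambda$ in $z_u,z_v$ with coefficients $O(\alpha+\beta)$,
\item a number $E\in[0,\alpha]$, and
\item a formula for a convex, differentiable, $\alpha$-Lipschitz function $\chi$ with $\chi(0)=\chi'(0)=0$,
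\end{itemize}
with the following property. Define
\[
D(\bz)=\psi\big(\bw\circ(\one+\bz)\big)-\psi(\bw)-\lambda(\bz),\qquad M(\bz)=\chi(z_v-z_u)+\frac{65}\tau Ez_u^2 .
\]
Then for every $\bz\in[-\frac12,1]^n$ with $\bw\circ(\one+\bz)\le\one$,
\[
M(\bz/K)\le D(\bz)/K,\qquad\text{and}\qquad D(\bz)\le M(\bz)\ \text{ if }|z_u|\le\tau/256 .
\]
\end{theorem}
\begin{proof}
Write $\xi=\xi(\bw)$ and $\sigma=sw_u^\tau$, and let $x$ be given by \eqref{eq:maximizer}. Put $E=\sigma x^{1+\tau}$. Since $\psi(\bw)=x\xi-E\ge0$, we have $E\le\alpha$. For $x'\in[0,1]$ and $d\in\R$ define
\[
B(x')=\sigma x'^{\,1+\tau}-E-\xi(x'-x),\qquad\chi_0(d)=\max_{0\le x'\le1}\big\{(x'-x)d-B(x')\big\}.
\]
The function $B$ is strictly convex, with minimum $B(x)=0$. So $\chi_0$ is convex, differentiable and $1$-Lipschitz, with $\chi_0(0)=\chi_0'(0)=0$. Its maximizer is given by \eqref{eq:maximizer} with $\xi+d$ in place of $\xi$. Set $\chi(t)=\frac14\chi_0(4\alpha w_vt)$.

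Abbreviate $z=z_u$, $d=\alpha w_v(z_v-z_u)$ and $\pi=(1+z)^\tau\in[\frac12,2]$. The rescaling gives
\[
\xi\big(\bw\circ(\one+\bz)\big)=(1+z)\xi+d .
\]
Take $\lambda(\bz)=x(\xi z+d)-\tau Ez$. Substituting $\sigma x'^{\,1+\tau}=B(x')+E+\xi(x'-x)$ into \eqref{eq:power} yields
\begin{equation}\label{eq:identity}
D(\bz)=\max_{0\le x'\le1}\big\{(x'-x)d-\pi B(x')+(x'-x)\xi\,(1+z-\pi)\big\}+E\,(1+\tau z-\pi).
\end{equation}
Since $\pi$ lies between $1$ and $1+z$, we have $|1+z-\pi|\le|z|$. Taylor's theorem gives
\[
\tau z^2/16\le1+\tau z-\pi\le2\tau z^2 .
\]
Let $\omega=|(x'-x)\xi|$, so the third summand inside the maximum has magnitude at most $\omega|z|$. Appendix~\ref{app:bregman} proves that, when $\omega>0$,
\begin{equation}\label{eq:bregman}
B(x')\ge\frac\tau{64}\cdot\frac{\omega^2}{\max(\omega,E)} .
\end{equation}

\emph{Upper bound.} Suppose $|z|\le\tau/256$. If $\omega\ge E$, then \eqref{eq:bregman} gives $\omega|z|\le B(x')/4$. If $\omega<E$, then
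\[
\omega|z|\le\frac{\tau\omega^2}{256E}+\frac{64}\tau Ez^2\le\frac{B(x')}4+\frac{64}\tau Ez^2 .
\]
Using $\pi\ge1/2$ and $2\tau\le1/\tau$ in \eqref{eq:identity}, we get $D(\bz)\le\frac14\chi_0(4d)+\frac{65}\tau Ez^2=M(\bz)$.

\emph{Lower bound.} If $\omega\le\tau E|z|/32$, then $\omega|z|\le\tau Ez^2/32$. Otherwise $\omega/\max(\omega,E)\ge\tau|z|/32$, and \eqref{eq:bregman} gives $\omega|z|\le2^{11}\tau^{-2}B(x')$. Since $\pi+2^{11}\tau^{-2}\le K/4$, the identity \eqref{eq:identity} implies
\[
D(\bz)\ge\max_{x'}\Big\{(x'-x)d-\frac K4B(x')\Big\}+\frac\tau{32}Ez^2=\frac K4\,\chi_0\Big(\frac{4d}K\Big)+\frac\tau{32}Ez^2 .
\]
The right side is at least $K\,M(\bz/K)$, because $65/(\tau K)\le\tau/32$.
\end{proof}

\subsection{The algorithm}

We first minimize a sum of power terms, $\Psi(\bw)=\ip{\bg}{\bw}+\sum_{j=1}^J\psi_j(\bw)$, all with the same $\tau$. Let $W\ge n+J+\|\bg\|_1+\sum_j(\alpha_j+\beta_j)$, so that $|\Psi|\le W$ on the cube.

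\begin{algorithm}[ht]
\caption{\textsc{PowerSolve}}\label{alg:power}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{A function $\Psi$ as above, accuracy $0<\delta<1$.}
\Output{A $\delta$-minimizer of $\Psi$ over $[0,1]^n$.}
Set $T_1=\lceil\log_2(4W/\delta)\rceil$, $\delta_1=\delta/(2T_1+4)$, $T_2=\lceil2K\ln(4W/\delta_1)\rceil$, $\delta_2=\delta_1/(8K)$ and $\bw=\one$\;
\For{$t=1,\dots,T_1$}{
$\bb\leftarrow\bw$\;
\For{$t'=1,\dots,T_2$}{
Form $P(\bz)=\ip{\bg\circ\bw}{\bz}+\sum_j(\lambda_j(\bz)+M_j(\bz))$ at $\bw$ (Theorem~\ref{thm:local})\;
Obtain $\tilde P$ by applying Lemma~\ref{lem:hinge} on $[-2,2]$, with error $\delta_2/(2J)$, to both summands of every $M_j$\;
Compute a $\delta_2$-minimizer $\bz$ of $\tilde P$ over $Z=\{\bz:\|\bz\|_\infty\le\tau/256,\ \bw\circ(\one+\bz)\in[\bb/2,\bb]\}$ (Lemma~\ref{lem:tension})\;
$\bw\leftarrow\bw\circ(\one+\bz)$\;
}
}
\Return $\bw$
\end{algorithm}

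\begin{lemma}\label{lem:power}
Algorithm~\ref{alg:power} is correct and runs in time $(J+n)^{1+o(1)}(\tau^{-1}\log(W/\delta))^{O(1)}$.
\end{lemma}
\begin{proof}
We first show that the inner loop ends at a $\delta_1$-minimizer over $[\bb/2,\bb]$. Write an exact minimizer over this box as $\bw^*=\bw\circ(\one+\bz^*)$. Then $\bz^*\in[-\frac12,1]^n$ and $\bz^*/(2K)\in Z$. By Theorem~\ref{thm:local} and Lemma~\ref{lem:hinge},
\begin{align*}
\Psi\big(\bw\circ(\one+\bz)\big)-\Psi(\bw)&\le P(\bz)\le\tilde P(\bz)+\delta_2\le\tilde P\Big(\frac{\bz^*}{2K}\Big)+2\delta_2\\
&\le\frac12P\Big(\frac{\bz^*}K\Big)+2\delta_2\le\frac{\Psi(\bw^*)-\Psi(\bw)}{2K}+2\delta_2 .
\end{align*}
By \eqref{eq:recurrence}, the error after $T_2$ steps is at most $\delta_1/2+4K\delta_2=\delta_1$.

Next we show that shrinking the box does not lose the optimum. Let $\bb^0=\one$, let $\bb^t$ be the value of $\bw$ after round $t$, and let $\Psi^*$ be the minimum over the cube. We claim that there is a point $\bo^t\in[0,\bb^t]$ with $\Psi(\bo^t)\le\Psi^*+t\delta_1$. This is clear for $t=0$. Given $\bo^t$, put $\bo^{t+1}=\bo^t\wedge\bb^{t+1}$. The point $\bo^t\vee\bb^{t+1}$ lies in $[\bb^t/2,\bb^t]$, where $\bb^{t+1}$ is a $\delta_1$-minimizer. So submodularity gives
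\[
\Psi(\bo^{t+1})\le\Psi(\bo^t)+\Psi(\bb^{t+1})-\Psi(\bo^t\vee\bb^{t+1})\le\Psi(\bo^t)+\delta_1 .
\]

The midpoint of $\bo^t$ and $\bb^t$ also lies in $[\bb^t/2,\bb^t]$. By convexity,
\[
\Psi(\bb^{t+1})-\Psi^*\le\tfrac12\big(\Psi(\bb^t)-\Psi^*\big)+(t/2+1)\delta_1 .
\]
The final error is therefore at most $2W2^{-T_1}+(T_1+2)\delta_1\le\delta$.

There are $T_1T_2$ calls to Lemma~\ref{lem:tension}. Each has $O(J\log(W/(\tau\delta)))$ hinges and coefficients of size $O(W/\tau)$.
\end{proof}

We now allow arbitrary convex functions of two-variable linear forms.

\begin{lemma}\label{lem:ridge}
Let $\Phi(\by)=\ip{\bg}{\by}+\sum_{j=1}^J\phi_j(\ip{\ba_j}{\by})$, where each $\ba_j$ has at most two nonzero entries. Suppose each $\phi_j:\R\to\R$ is convex, differentiable and $1$-Lipschitz, with $\phi_j'$ computable in constant time. Let $W\ge n+J+\|\bg\|_1+\sum_j\|\ba_j\|_1$ and $0<\delta<1$. Then a $\delta$-minimizer of $\Phi$ over $Q$ can be computed in time $(J+n)^{1+o(1)}\log^{O(1)}(W/\delta)$.
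\end{lemma}
\begin{proof}
Let $\delta_1$ be a small constant multiple of $\delta$, and set $\tau=1/\log_2(4W/\delta_1)$. We describe one step from a point $\by\in Q$.

Put $R(\bh)=\Phi(\by+\bh)-\Phi(\by)$. Subtract from each $\phi_j$ its tangent at $\ip{\ba_j}{\by}$, and apply Lemma~\ref{lem:hinge} to the remainder on $[-W,W]$ with error $\delta_1/J$. After absorbing the weights into the hinges, we obtain
\[
\tilde R(\bh)=\ip{\nabla\Phi(\by)}{\bh}+\sum_{(\ba,s)}(\ip{\ba}{\bh}-s)_+ .
\]
Here each $\ba$ has at most two nonzero entries, each $s$ is positive, and $\sum\|\ba\|_1\le4W$. For $\|\bh\|_\infty\le1$ we have $R(\bh)\le\tilde R(\bh)+\delta_1$ and $\tilde R(\bh/2)\le R(\bh)/2$.

Introduce variables $\bw=(\bw^+,\bw^-)\in[0,1]^{2n}$ and set
\[
\bh(\bw)=(\one-\by)\circ\bw^+-\by\circ\bw^- ,
\]
so that $\by+\bh(\bw)\in Q$. Consider a hinge whose vector $\ba$ is supported on two distinct indices $i,i'$. We can write $a_ih_i=p_i-q_i$, where one of $p_i,q_i$ is a non-negative multiple of $w_i^+$ and the other is a non-negative multiple of $w_i^-$. Do the same for $i'$. Then
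\[
\ip{\ba}{\bh(\bw)}=\xi^1+\xi^2,\qquad\xi^1=p_i-q_{i'},\qquad\xi^2=p_{i'}-q_i .
\]
Replace the hinge by the two power terms with forms $\xi^1,\xi^2$ and threshold $s/2$. Let $\Psi(\bw)$ be the sum of all these power terms and $\ip{\nabla\Phi(\by)}{\bh(\bw)}$. By Lemma~\ref{lem:basic}, the two power terms add up to at least the hinge. Hence
\begin{equation}\label{eq:upper}
R(\bh(\bw))\le\Psi(\bw)+\delta_1 .
\end{equation}

For the converse, let $\by+\bh^*$ minimize $\Phi$. Choose $\bw^*$ with $\bh(\bw^*)=\bh^*$ such that, for each $i$, one of $w_i^{*+},w_i^{*-}$ is zero. At $\bw^*$ we have $p_iq_i=p_{i'}q_{i'}=0$, so $\xi^1$ and $\xi^2$ do not have opposite signs. It follows that, at $\bw^*$,
\[
\Big(\frac{\xi^1}{16}-\frac s8\Big)_++\Big(\frac{\xi^2}{16}-\frac s8\Big)_+\le\Big(\frac{\xi^1+\xi^2}{16}-\frac s8\Big)_+=\frac18\big(\ip{\ba}{\bh^*/2}-s\big)_+ .
\]
The last part of Lemma~\ref{lem:basic} applies at the point $\bw^\circ=\bw^*/16+2^{-1/\tau}\one$ of the cube. It gives
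\begin{equation}\label{eq:lower}
\Psi(\bw^\circ)\le\frac18\tilde R(\bh^*/2)+O(2^{-1/\tau}W)\le\frac1{16}R(\bh^*)+O(\delta_1).
\end{equation}

Compute a $\delta_1$-minimizer $\bw$ of $\Psi$ with Algorithm~\ref{alg:power}, and move to $\by+\bh(\bw)$. By \eqref{eq:upper} and \eqref{eq:lower}, the error of $\Phi$ is multiplied by at most $15/16$, up to an additive $O(\delta_1)$. The initial error is at most $W$, so $O(\log(W/\delta))$ steps suffice by \eqref{eq:recurrence}. Each $\Psi$ has $O(J\log(W/\delta))$ terms, and Lemma~\ref{lem:power} gives the running time.
\end{proof}

The multipliers required by Algorithm~\ref{alg:main} come from smoothing the model.

\begin{lemma}\label{lem:model}
Suppose the cuts are $L$-Lipschitz, $\rho_0$ is $mL$-Lipschitz, $L\ge1$ and $0<\gamma<1$. Then $\by'$ and $\theta$ satisfying \eqref{eq:model} can be computed in time $(mN+n)^{1+o(1)}\log^{O(1)}(mL/\gamma)$.
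\end{lemma}
\begin{proof}
Put $\mu=\gamma/m$ and $\phi(t)=\max_{0\le\theta\le1}\{\theta t-\mu\theta^2/2\}$. Then $\phi(t)\ge t_+-\mu/2$, and $\phi'$ is $1/\mu$-Lipschitz. Let $\Phi=\rho_0+\frac1N\sum_{e,j}\phi(a_{ej})$ and $S=mL^2/\mu$. Use Lemma~\ref{lem:ridge} to find a $\gamma^2/(8S)$-minimizer $\by'$ of $\Phi$, and set $\theta_{ej}=\phi'(a_{ej}(\by'))$.

For $\by''\in Q$ and $t\in[0,1]$,
\[
-\frac{\gamma^2}{8S}\le\Phi\big(\by'+t(\by''-\by')\big)-\Phi(\by')\le t\ip{\nabla\Phi(\by')}{\by''-\by'}+\frac{St^2}2 .
\]
Taking $t=\gamma/(2S)$ shows that $\ip{\nabla\Phi(\by')}{\by''-\by'}\ge-\gamma/2$. The affine function in \eqref{eq:model} has gradient $\nabla\Phi(\by')$. Its value at $\by'$ is at least $\Phi(\by')\ge H(\by')-\gamma/2$. This proves \eqref{eq:model}.
\end{proof}

We can now assemble the running time, in the generality needed for Theorem~\ref{thm:dichotomy}.

\begin{theorem}\label{thm:general}
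If all terms are $\kappa$-determined and have oracles of bound $1$, then Algorithm~\ref{alg:main} computes an $\eps$-minimizer in time $m^{1+o(1)}(k\kappa\log\frac1\eps)^{O(1)}$.
\end{theorem}
\begin{proof}
Let $\Lambda=\log(mk\kappa/\eps)$. The parameters of the algorithm satisfy $\log(L/\delta)=O(\Lambda^2)$ and $N=O(k^2\kappa^2\Lambda^6)$. Lemma~\ref{lem:progress} gives correctness and a bound of $O(\kappa N\Lambda)$ iterations. Each iteration makes $m$ calls to Lemma~\ref{lem:cuts} and one call to Lemma~\ref{lem:model}. The total is $m^{1+o(1)}(k\kappa\Lambda)^{O(1)}$, and the powers of $\log m$ are absorbed by $m^{o(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:lattice}, Theorem~\ref{thm:general} applies with $\kappa=k^2$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Piecewise-linear terms}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
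Write $f\in\Gamma$ as $\max_{i\le r}\ell_i$, where the affine functions $\ell_i$ are distinct and each attains the maximum on a full-dimensional cell $C_i$ of the cube. Write $i\sim i'$ if $C_i$ and $C_{i'}$ share a facet.

\emph{Part 1.} Within the cube, $C_i$ is cut out by the inequalities $\ell_{i'}\le\ell_i$ for $i'\sim i$. Hoffman's bound \cite{Hof52} says that the distance to a nonempty polyhedron is at most a constant times the largest violation of its inequalities. The function $f-\ell_i$ is Lipschitz and vanishes on $C_i$. So there is a constant $C$, depending only on $\Gamma$, with
\begin{equation}\label{eq:hoffman}
f-\ell_i\le C\max_{i'\sim i}(\ell_{i'}-\ell_i)_+\qquad\text{on the cube, for all }i,
\end{equation}
where an empty maximum is $0$. Multiplying by $c\ge0$ and substituting the maps $T_j$ preserves \eqref{eq:hoffman}. Each difference $\ell_{i'}-\ell_i$ with $i'\sim i$ still depends on at most two variables. We keep the names $f$ and $\ell_i$ for the resulting term and its pieces.

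Let $\ell\le f$ be affine and $\rho=f-\ell$. By the minimax theorem there are convex weights $\lambda_i$ such that $\rho'=\sum_i\lambda_i\ell_i-\ell$ is non-negative on the cube. Then
\[
\rho=\rho'+\sum_i\lambda_i(f-\ell_i),
\]
and all summands are non-negative. Fix $\by$ and put $\nu=\max_{u\ne v}\rho_{uv}(\by)$. Any function of two variables that lies below $\rho$ is at most $\nu$ at $\by$. This applies to $\lambda_i(\ell_{i'}-\ell_i)_+$ for $i'\sim i$, so \eqref{eq:hoffman} gives $\lambda_i(f-\ell_i)(\by)\le C\nu$. The function $\rho'$ is a sum of at most $k$ non-negative affine functions of one variable, so $\rho'(\by)\le k\nu$.

Thus every such term is $(k+rC)$-determined, and linear terms are $1$-determined. Divide the objective by $O(W)$ and apply Theorem~\ref{thm:general}.

\emph{Part 2.} Take a crease that involves at least three variables, say the first three. Near a generic point $\bp$ of the crease, only its two pieces are active. So there is a constant $r_0>0$ such that
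\[
f(\bp+\bd)=f(\bp)+\ip{\bg}{\bd}+|\ip{\ba}{\bd}|\qquad\text{for }\|\bd\|_\infty\le r_0,
\]
with $a_1a_2a_3\ne0$. Let $U_1,U_2,U_3$ be affine functions of one variable each, bounded in magnitude by $R$. Put $t=r_0\min_{j\le3}|a_j|/R$, set $d_j=tU_j/a_j$ for $j\le3$, and set the other coordinates of $\bd$ to zero. Then $t^{-1}f(\bp+\bd)$ equals $|U_1+U_2+U_3|$ plus an affine function. Linear terms cancel the latter up to a known constant.

Now consider a row $\sum_{j=1}^dA_jy_{i_j}-b$, and let $R=|b|+\sum_j|A_j|$. Put $z_0=-b$, and introduce variables $z_1,\dots,z_d\in[-R,R]$, rescaled to the unit interval. The expression
\[
|z_d|+\sum_{j=1}^d|z_j-z_{j-1}-A_jy_{i_j}|
\]
is a sum of $d+1$ terms of the kind just constructed. By the triangle inequality it is at least $|\sum_jA_jy_{i_j}-b|$, and equality holds when the $z_j$ are the partial sums. Doing this for all rows gives the required instance. Any $\eps$-minimizer of it restricts to an $\eps$-minimizer of the original problem.
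\end{proof}

\subsection{Discrete problems}

A function $g$ on $\{0,\dots,D\}^k$ is \emph{L$^\natural$-convex} if
\[
g(\bp)+g(\bq)\ge g\big(\lfloor(\bp+\bq)/2\rfloor\big)+g\big(\lceil(\bp+\bq)/2\rceil\big)\qquad\text{for all }\bp,\bq .
\]
Such a function is submodular, and its extension $\hat g(\by)=\int_0^1g(\lfloor\by+t\one\rfloor)\,dt$ is convex on $[0,D]^k$ \cite[Chapter 7]{Mur03}.

A \emph{valued constraint satisfaction problem} is specified by a set of cost functions on a finite set of labels. An instance is a non-negatively weighted sum of these functions applied to tuples of variables, and the goal is a labeling of least cost. We need the classification of Huber, Krokhin and Powell \cite{HKP14}, which includes the earlier case of two labels. For a finite set of rational-valued functions on at most three labels, either the problem is NP-hard or one of the following holds.
\begin{enumerate}
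\item[(i)] There is a totally ordered subset of the labels on which all the functions are submodular, and every instance has an optimal labeling that uses only this subset.
\item[(ii)] For some $0<\alpha\le1$, the labels can be named $-\alpha,0,1$ so that all the functions are \emph{$\alpha$-bisubmodular}.
\end{enumerate}
For $\by\in[-\alpha,1]^k$ and $t\in[0,1]$, let $\sigma_t(\by)_i$ be $1$ if $y_i>t$, be $-\alpha$ if $y_i<-\alpha t$, and be $0$ otherwise. A function $g$ is $\alpha$-bisubmodular exactly when $\hat g(\by)=\int_0^1g(\sigma_t(\by))\,dt$ is convex \cite{HK14,FTY14}.

\begin{proof}[Proof of Corollary~\ref{cor:discrete}]
\emph{Part 1.} The map $\by\mapsto\lfloor\by+t\one\rfloor$ commutes with $\wedge$ and $\vee$, so each extension $\hat g_e$ is submodular. Its value and a subgradient are obtained by sorting the fractional parts of $\by$ and evaluating $g_e$ at $k+1$ points. After scaling to the unit cube, this oracle has bound $2kDW$.

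Theorem~\ref{thm:main} finds a $\frac12$-minimizer $\by$ of $\sum_e\hat g_e$. Its value is the average cost of the points $\lfloor\by+t\one\rfloor$. The cheapest of these points is thus within $\frac12$ of the integer optimum, and hence is optimal. It is found by sweeping $t$, during which each term changes at most $k$ times.

\emph{Part 2.} Scale the costs to integers. In case (i), encode each label by at most two threshold bits. Each term becomes a submodular function on a ring family. It extends to a submodular function on all bit strings by rounding each invalid code up to a valid one and adding a large constant penalty for doing so \cite[Section 6]{Sch00}. This preserves the optimum, and Part 1 with $D=1$ applies. This case also follows from \cite{AKM21}.

In case (ii), each $\hat g$ is convex, and it is affine on every cell of the arrangement of hyperplanes $y_i=0$, $y_i=y_j$ and $y_i=-\alpha y_j$. All its creases therefore involve at most two variables. Part 1 of Theorem~\ref{thm:dichotomy} finds a $\frac12$-minimizer $\by$ of the sum of the extensions. As before, the cheapest labeling $\sigma_t(\by)$ is optimal and is found by a sweep.
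\end{proof}

\section*{AI Methodology}

This paper and its proofs were produced by an AI system. The algorithm has not been implemented, and the proofs have not been checked with a proof assistant.

\appendix

\section{Details on the flow subroutine}\label{app:flow}

\begin{proof}[Proof of Lemma~\ref{lem:tension}]
Write $Z=\prod_i[-l_i,r_i]$ with $l_i,r_i\ge0$. Round $g_i,c_j,s_j,l_i,r_i$ toward zero to multiples of $1/U$. The box can only shrink, and each of its old points is within $1/U$ of the new box. The objective changes by $O((M+n)W/U)$ everywhere. For a suitable $U=O((M+n)W/\delta)$, an exact solution of the rounded problem is therefore a $\delta$-minimizer. After scaling, all data are integers.

Build a network on the nodes $0,\dots,n$. For each $j$, add an arc $u_j\to v_j$ of capacity $c_j$ and cost $s_j$. For each $i\ge1$, add uncapacitated arcs $0\to i$ of cost $r_i$ and $i\to0$ of cost $l_i$. Require net outflow $g_i$ at each node $i\ge1$. The linear programming dual of this minimum-cost flow problem is the problem in the lemma.

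Opposite flows between $0$ and $i$ can be canceled without raising the cost. So some optimal flow puts at most $\sum_i|g_i|+\sum_jc_j$ on each uncapacitated arc, and Theorem~\ref{thm:flow} applies with this bound as their capacity. The flow it returns is optimal in the original network, so its residual graph there has no negative cycle. Let $z_i$ be the distance from $0$ to $i$ in the residual graph. Then $\bz$ is feasible and satisfies complementary slackness, so it is optimal.

To compute the distances, call Theorem~\ref{thm:flow} once more on the residual graph. Give every arc capacity $n$, and send one unit from $0$ to each other node. A shortest-path tree gives a feasible flow of cost $\sum_iz_i$. Hence every arc used by an optimal flow has zero reduced cost with respect to $\bz$. Every node is reachable from $0$ through used arcs, so a graph search along them recovers $\bz$.
\end{proof}

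\section{Curvature of a power term}\label{app:bregman}

We prove \eqref{eq:bregman}, in the notation of Theorem~\ref{thm:local}. If $\xi\le0$, then $x=E=0$ and $B(x')\ge|\xi|x'=\omega$, which suffices.

Suppose $\xi>0$, so that $x>0$ and $E>0$. Put $\xi_0=(1+\tau)E/x$ and $r=x'/x-1\ge-1$. By \eqref{eq:maximizer}, either $\xi=\xi_0$, or $\xi>\xi_0$ and $x=1\ge x'$. In both cases
\[
B(x')=E\,b(r)+\omega_1,\qquad\omega=\omega_0+\omega_1,
\]
where
\[
b(r)=(1+r)^{1+\tau}-1-(1+\tau)r,\qquad\omega_0=(1+\tau)E|r|,\qquad\omega_1=(\xi-\xi_0)|x'-x| .
\]
On $(-1,1]$ we have $b''\ge\tau/2$, so $b(r)\ge\tau r^2/4$ for $|r|\le1$. For $r\ge1$, convexity gives $b(r)\ge r\,b(1)\ge\tau r/4$. Thus $b(r)\ge\frac\tau4\min(r^2,|r|)$ for all $r\ge-1$.

If $\omega_1\ge\omega/2$, then $B(x')\ge\omega/2$, and we are done. Otherwise $\omega_0\ge\omega/2$, so $|r|\ge\omega/(4E)$. Then
\[
B(x')\ge\frac{\tau E}4\min\Big(\frac{\omega^2}{16E^2},\frac\omega{4E}\Big)\ge\frac\tau{64}\cdot\frac{\omega^2}{\max(\omega,E)} .
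\]

\end{document}
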